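\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
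\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bs}{\backslash}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\reg}{\mathrm{reg}}

\title[Geodesic submanifolds in negative curvature]{Arithmeticity, orbit closures and totally geodesic submanifolds of negatively curved analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed real analytic manifold of negative curvature with infinitely many maximal closed totally geodesic submanifolds of dimension at least nine is locally symmetric and arithmetic. The codimension is arbitrary. We also extend the theorem of Ratner and Shah to this setting: the closure of a complete totally geodesic submanifold of dimension at least nine is a closed totally geodesic submanifold. Both statements fail in dimension eight. They follow from a structure theorem, valid in all dimensions, whose only exceptions come from subspaces of dimension two, four or eight. The main new tool is a theorem on subanalytic sets invariant under the geodesic flow.
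\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In what follows, $M=\Gam\bs X$ is a closed connected real analytic Riemannian manifold of negative sectional curvature, with universal cover $X$. A \emph{geodesic subspace} is a complete connected totally geodesic submanifold of $X$. If its stabilizer in $\Gam$ acts cocompactly on it, we call it \emph{periodic} and call its image in $M$ a \emph{closed geodesic submanifold}. The latter is \emph{maximal} if the subspace is maximal among periodic subspaces other than $X$. Our first result is the following.

\begin{thm}[Arithmeticity]\label{thm:main}
If $M$ contains infinitely many maximal closed geodesic submanifolds of dimension at least $9$, then $M$ is locally symmetric and arithmetic.
\end{thm}

When $M$ is assumed to be locally symmetric this is known, with $2$ in place of $9$. Bader, Fisher, Miller and Stover proved it for real and complex hyperbolic manifolds \cite{BFMS1,BFMS2}; see also Margulis--Mohammadi \cite{MM} for hyperbolic $3$-manifolds and Baldi--Ullmo \cite{BU} for complex subvarieties. The remaining rank one lattices are always arithmetic \cite{Corlette,GS}. We quote these theorems in the last step, and our contribution is that local symmetry need not be assumed.

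The closest earlier work in variable curvature is that of Filip, Fisher and Lowe \cite{FFL}. They proved the analogue of Theorem~\ref{thm:main} for hypersurfaces when $\dim M\ge3$, and conjectured that it extends to maximal submanifolds of higher codimension. Theorem~\ref{thm:main} confirms this for analytic metrics from dimension nine on, however large the codimension.

The proofs in \cite{BFMS1,BFMS2} start from Ratner's theorems, which require a homogeneous space. Our second result is a geometric form of the orbit closure theorem in variable curvature.

\begin{thm}[Orbit closures]\label{thm:closure}
Let $L$ be a geodesic subspace of dimension at least $9$. Then the closure of its image in $M$ is a closed geodesic submanifold, and this submanifold is locally symmetric unless $L$ is periodic. Moreover, all but finitely many closed geodesic submanifolds of dimension at least $9$ are locally symmetric.
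\end{thm}

For locally symmetric $M$ this is due to Ratner \cite{Ratner}, and in constant curvature also to Shah \cite{Shah}. In variable curvature, it is shown in \cite{FFL} that a nonperiodic hypersurface forces $M$ to be hyperbolic if $\dim M\ge3$ is neither divisible by $4$ nor equal to $134$. The number $9$ cannot be lowered in either theorem.

\begin{thm}[Sharpness]\label{thm:sharp}
For $k=4$ and $k=8$ there is a closed negatively curved analytic manifold of dimension $3k+1$ that contains infinitely many maximal closed geodesic submanifolds of dimension $k$ and is not homotopy equivalent to any closed locally symmetric manifold. It also contains a complete totally geodesic submanifold of dimension $k$ whose closure is not totally geodesic.
\end{thm}

We now state the general result behind Theorems~\ref{thm:main} and~\ref{thm:closure}. The tangent planes to $k$-dimensional geodesic subspaces fill out a subanalytic subset of the Grassmann bundle of $M$. A \emph{family} is a connected subanalytic submanifold of this bundle formed by all the tangent planes of some collection of geodesic subspaces, called its \emph{members}. It is \emph{nontrivial} if its dimension exceeds $k$. We say that a family \emph{has rotations} if, for each geodesic in each member, some nonzero infinitesimal deformation of that member within the family vanishes along the geodesic. For instance, the $k$-planes in a real hyperbolic manifold of dimension greater than $k\ge2$ have rotations, while the complex lines in a complex hyperbolic manifold do not.

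\begin{thm}[Families]\label{thm:families}
Let $Z$ be a nontrivial family of geodesic subspaces of dimension $k\ge2$.
\begin{enumerate}
\item If $Z$ does not have rotations, then $k\in\{2,4,8\}$ and $\dim M\ge 2k-1$.\label{fam:no}
\item If $Z$ has rotations, then each member of $Z$ is properly contained in a geodesic subspace that is a symmetric space.\label{fam:yes}
\end{enumerate}
\end{thm}

\begin{cor}[Finiteness]\label{cor:finite}
There are finitely many closed geodesic submanifolds $N_1,\dots,N_r$ of $M$ such that each geodesic subspace $L$ of dimension at least $2$ satisfies one of the following:
\begin{enumerate}
\item $L$ is a lift of some $N_i$;
\item $L$ is contained in a lift of some $N_i$ that is locally symmetric;
\item $L$ is contained in a member of a nontrivial family without rotations, whose dimension $k$ is $2$, $4$ or $8$ and satisfies $2k-1\le\dim M$.
\end{enumerate}
\end{cor}

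In particular, if $M$ is not locally symmetric, then outside of dimensions $1$, $2$, $4$ and $8$ there are only finitely many $\Gam$-orbits of geodesic subspaces that are maximal among all proper geodesic subspaces, and these are periodic. The third alternative is impossible for a hypersurface when $\dim M\ge4$, so the corollary also removes the dimension restrictions from the result of \cite{FFL} on nonperiodic hypersurfaces.

Our replacement for homogeneous dynamics is a theorem about the geodesic flow alone. Let $E^s$ and $E^u$ be its stable and unstable bundles.

\begin{thm}[Invariant sets]\label{thm:invariant}
Let $\Lambda\subset T^1M$ be a nonempty subanalytic set that is invariant under the geodesic flow.
\begin{enumerate}
\item The dimension of $\Lambda$ is an odd number $2e+1$. At each point where $\Lambda$ is an analytic manifold of this dimension, its tangent space meets both $E^s$ and $E^u$ in subspaces of dimension $e$.\label{inv:split}
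\item The set $\Lambda$ contains a closed orbit.\label{inv:closed}
\end{enumerate}
\end{thm}

The question of whether a compact invariant submanifold of an Anosov system is again Anosov goes back to Hirsch, and was studied by Ma\~n\'e for tori \cite{Mane} and by Zeghib for flows \cite{Zeghib}. For us it is essential that $\Lambda$ may be singular and need not be closed. Part \eqref{inv:closed} then says that an invariant subanalytic condition holds everywhere once it holds on closed orbits.

We briefly explain the proofs. If Theorem~\ref{thm:invariant}\eqref{inv:split} fails, then $\Lambda$ contains an unstable manifold of more than half its dimension, and the endpoints of that manifold form a sphere $Y\subset\partial X$. By induction, the rays that converge to the singularities of $\Lambda$ are too few to disconnect $Y$. A connectedness argument then shows that all geodesics with both endpoints in $Y$ lie in $\ol\Lambda$, and there are too many of these. The same argument, applied to a family without rotations, joins one point of $\partial X$ to all points at infinity of a member $L$ by members that vary continuously. This trivializes the tangent bundle of the sphere $\partial L$, which is where $2$, $4$ and $8$ come from. For a family with rotations, Wronskians of deformations give Killing fields on the members. The rotations span a representation of the resulting Lie algebra, and the theory of $\mathfrak{sl}_2$ shows that they sweep out a larger geodesic subspace. The idea of using analyticity to pass from infinitely many submanifolds to a continuous family comes from \cite{FFL}, and the use of the topology of spheres to constrain frame flows goes back to Brin and Gromov \cite{BG}.

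The paper is organized as follows. In \S\ref{sec:prelim} we fix notation for flows, subanalytic sets and families. Section~\ref{sec:tools} develops the tools for Theorem~\ref{thm:invariant}, which is proved in \S\ref{sec:invariant}. The two parts of Theorem~\ref{thm:families} are proved in \S\ref{sec:norot} and \S\ref{sec:rot}, and the main results are deduced in \S\ref{sec:main}. Finally, \S\ref{sec:final} contains the proof of Theorem~\ref{thm:sharp} and describes what remains open.

\section{Preliminaries on geodesic flows and families}\label{sec:prelim}

We scale the metric so that the sectional curvature is at most $-1$.

\subsection{The geodesic flow and its extensions}\label{ssec:flow}

Let $\ph_t$ be the geodesic flow and $\Xi$ its generator, so that $T(T^1M)=E^s\oplus\R\Xi\oplus E^u$. We identify tangent vectors at $v$ with Jacobi fields along the geodesic $c_v$ that have constant tangential part. A subspace is \emph{split} if it is the sum of its intersections with the three summands.

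For $v\in T^1X$, let $v^+\in\partial X$ be the forward endpoint of $c_v$. We give each strong unstable leaf the path metric of the corresponding horosphere. These leaves have uniformly bounded geometry, $\ph_{-t}$ multiplies distances in them by at most $e^{-t}$, and $v\mapsto v^+$ maps each leaf homeomorphically onto the complement of a point in $\partial X$.

\begin{lemma}\label{lem:linear}
Let $P$ be a subspace of $T_v(T^1M)$.
\begin{enumerate}
\item If $t_n\to+\infty$ and $D\ph_{t_n}P\to P'$, then $P'$ is split and $\dim(P'\cap E^s)=\dim(P\cap E^s)$.\label{lin:limit}
\item If $P\subset E^s\oplus E^u$ is split and $J\in (E^s\oplus E^u)\ssm P$, then the distance from $D\ph_tJ$ to $D\ph_tP$ tends to infinity either as $t\to+\infty$ or as $t\to-\infty$.\label{lin:quot}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P=P_-\oplus P_0\oplus P_+$, where $P_-=P\cap E^s$ and $P_-\oplus P_0=P\cap(E^s\oplus\R\Xi)$. The images of the three summands accumulate on subspaces of $E^s$, $\R\Xi$ and $E^u$, respectively. This proves \eqref{lin:limit}. For \eqref{lin:quot}, note that the forward flow expands $E^u/(P\cap E^u)$ and the backward flow expands $E^s/(P\cap E^s)$.
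\end{proof}

Let $\cG_k$ be the bundle of $k$-planes $\Pi$ in $TM$, let $\cV_k$ be the bundle of pairs $w=(v,\Pi)$ with $v\in\Pi$ a unit vector, and let $\cF_k$ be the bundle of orthonormal $k$-frames. Define $p:\cV_k\to T^1M$ by $p(w)=v$, and note that $\cV_1=T^1M$. A tilde denotes the preimage in the corresponding bundle over $X$, and we write $c_w=c_v$ and $w^+=v^+$.

Parallel transport lifts $\ph_t$ to $\cV_k$ and $\cF_k$, and the lifts map fibers over $T^1M$ isometrically to fibers. Every point over a closed orbit is therefore \emph{recurrent}, by which we mean recurrent in both time directions.

Points $w,w'\in\wt\cV_k$ are \emph{asymptotic} if $d(\ph_tw,\ph_{t+\tau}w')\to0$ as $t\to+\infty$ for some $\tau\in\R$. We will use the standard stable holonomy of the frame flow; see \cite[\S2.2]{FFL}. Namely, if $(v')^+=w^+$, then exactly one point $w'$ over $v'$ is asymptotic to $w$. Both $w'$ and $\tau$ depend continuously on $(w,v')$, and the convergence is locally uniform. In particular, being asymptotic is a closed equivalence relation.

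\subsection{Subanalytic sets}\label{ssec:subanalytic}

Our subanalytic sets lie in compact analytic manifolds. A subset of a vector bundle is called subanalytic if it is so in the fiberwise projective compactification. This class contains every set defined from its members by a first order formula, and we will use this without further comment. A \emph{subanalytic submanifold} is an embedded analytic submanifold that is also a subanalytic set. We need the following facts about a nonempty subanalytic set $A$; see \cite{BM,vdDM}.

\begin{enumerate}
\item[(S1)] The set $A$ has finitely many components and finite Hausdorff measure in dimension $\dim A$, and $\dim(\ol A\ssm A)<\dim A$.
\item[(S2)] The set $A^{\reg}$ of points of $A$ near which it is an analytic submanifold of dimension $\dim A$ is subanalytic, and $\dim(A\ssm A^{\reg})<\dim A$.
\item[(S3)] If $A$ and $S$ are disjoint subanalytic submanifolds, then the points of $S$ at which Whitney's conditions (a) and (b) fail for $(A,S)$ form a subanalytic set of dimension less than $\dim S$.
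\end{enumerate}

Whitney's conditions at $b\in S$ say that if $x_n\in A$ and $y_n\in S$ tend to $b$, then any limit of $T_{x_n}A$ contains both $T_bS$ and the corresponding limits of the secant lines $x_ny_n$. They are invariant under diffeomorphisms.

For sets that are not subanalytic, $\dim$ denotes topological dimension \cite{HW}. The two notions agree on subanalytic sets.

\subsection{Families and their Jacobi fields}\label{ssec:families}

Let $\cP_k\subset\cG_k$ be the set of planes tangent to geodesic subspaces. By analyticity, $\Pi\in\cP_k$ if and only if the second fundamental form of the immersion $\exp|_\Pi$ vanishes on the unit ball, or even just near the origin. Thus $\cP_k$ is compact and subanalytic. The tangent planes of a single geodesic subspace form a \emph{leaf} of $\cP_k$, and a union of leaves is \emph{saturated}. In this language, a family is a connected saturated subanalytic submanifold.

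\begin{lemma}\label{lem:strata}
If $A\subset\cP_k$ is saturated and subanalytic, then so are $\ol A$ and $A^{\reg}$. Consequently $\cP_k$ is a finite union of families.
\end{lemma}

\begin{proof}
Let $\cD$ be the distribution on $\cG_k$ whose value at $\Pi$ is the horizontal lift of $\Pi$. The leaves are integral manifolds of $\cD$. The flows of the analytic sections of $\cD$ generate a group of analytic diffeomorphisms of $\cG_k$ whose orbits in $\cP_k$ are the leaves. This group preserves $A$, and hence $\ol A$ and $A^{\reg}$. The last statement follows from (S1) and (S2) by induction on dimension.
\end{proof}

For a geodesic subspace $L$, let $E_L$ be the space of sections of its normal bundle that restrict to Jacobi fields along all geodesics in $L$. If $f\in E_L$, then $|f|$ is convex. The Jacobi equation gives the symmetric part of $\nabla^2f$ in terms of $f$, and the Ricci identity gives the skew part. Setting $\|f\|_x=|f(x)|+|\nabla f(x)|$, we obtain
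\begin{equation}\label{eq:jet}
|\nabla^2f|\le C|f|\qquad\text{and}\qquad \|f\|_y\le e^{Cd(x,y)}\|f\|_x,
\end{equation}
where $C$ depends only on $M$. In particular, $f$ is determined by its $1$-jet at any point.

For $\xi\in\partial L$, let $E_L(\xi)$ be the space of $f\in E_L$ such that $\|f\|_{c(t)}\to0$ along a ray $c$ in $L$ with endpoint $\xi$. By \eqref{eq:jet}, the choice of ray does not matter.

\begin{lemma}\label{lem:strong}
Suppose that $\liminf_{t\to+\infty}\|f\|_{c(t)}=0$. Then
\[
\|f\|_{c(t)}\le(1+C)e^{-t}|f(c(0))|\qquad\text{for } t\ge0.
\]
Consequently, the condition $f\in E_L(\xi)$ is preserved under limits of $(L,\xi,f)$, and $E_L(\xi)\cap E_L(\eta)=0$ for $\xi\ne\eta$.
\end{lemma}

\begin{proof}
By convexity $f$ is a stable Jacobi field along $c$, so $|f(c(t))|\le e^{-t}|f(c(0))|$. Integrating the first inequality in \eqref{eq:jet} from $t$ to infinity gives the estimate. An element of $E_L(\xi)\cap E_L(\eta)$ is bounded along the geodesic joining $\xi$ to $\eta$. It therefore vanishes there, and by the estimate so does its $1$-jet.
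\end{proof}

Now let $Z$ be a family of dimension $k+d$ with $k\ge2$. Its members are the leaves of an analytic foliation of $\wt Z$, so they are locally parametrized by a $d$-dimensional manifold. The normal velocity of a curve of members through $L$ lies in $E_L$, because any geodesic of $L$ can be varied through geodesics in these members. The $1$-jet of this velocity at a point with tangent plane $\Pi$ is the corresponding vector in
\[
T_\Pi Z/\cD_\Pi\subset T_\Pi\cG_k/\cD_\Pi=\Pi^\perp\oplus\Hom(\Pi,\Pi^\perp).
\]
The tangent space at $L$ to the manifold of members is thus a $d$-dimensional subspace $F_L\subset E_L$.

Let $T^1Z\subset\cV_k$ be the preimage of $Z$. It is a connected invariant subanalytic submanifold of dimension $2k-1+d$, foliated by the unit tangent bundles of the members. For $w=(v,\Pi)$ tangent to $L$, set
\[
K_w=\{f\in F_L: f\text{ vanishes along }c_w\}.
\]
The kernel of $dp$ on $T_w(T^1Z)$ is isomorphic to $K_w$, and its image is the sum of $T_v(T^1L)$ and the space of restrictions to $c_w$ of elements of $F_L$. The family has rotations exactly when $K_w\neq0$ for all $w$. By analyticity, $\dim K_w$ takes its minimal value on an open dense set.

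\section{Preliminaries for the proof of Theorem~\ref{thm:invariant}}\label{sec:tools}

\subsection{Rays converging to a small set}\label{ssec:rays}

For a compact set $B\subset T^1M$, let $\cR(B)\subset\partial X$ be the set of endpoints $v^+$ such that the image of $\ph_tv$ in $T^1M$ converges to $B$ as $t\to+\infty$. The next lemma uses an argument of Buyalo and Lebedeva for self-similar spaces \cite{BL}.

\begin{lemma}\label{lem:width}
If $\wt B$ meets every strong unstable leaf in a set of dimension at most $m$, then $\dim\cR(B)\le m$.
\end{lemma}

\begin{proof}
We may assume that $B$ is nonempty. Say that a subset of a leaf has property $P(\delta,\eps)$ if it is covered by $m+1$ collections of sets of diameter at most $\delta$, where distinct sets in the same collection are at distance at least $\eps$. Let $B_\eps$ be the closed $\eps$-neighborhood of $\wt B$ in $T^1X$.

A compact metric space of dimension at most $m$ is covered by $m+1$ finite collections, each consisting of disjoint closed sets of arbitrarily small diameter \cite{Ostrand}. Apply this to the intersection of $\wt B$ with a closed ball of radius $2$ in a leaf. Slight enlargements of the resulting sets cover the intersection of the ball with $B_\eps$ for small $\eps$, and they can be moved to nearby leaves with little distortion. By compactness of $T^1M$, for each $\delta\in(0,1]$ there is therefore a positive $\eps(\delta)\le\delta$ such that the intersection of $B_{\eps(\delta)}$ with any unit ball in any leaf has property $P(\delta,\eps(\delta))$.

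Next, suppose that $A$ has property $P(\delta,\eps)$ and $A'$ has property $P(\delta',\eps')$, where $\eps'\le\delta'\le\eps/5$. Then $A\cup A'$ has property $P(\delta+4\delta',\eps')$. Indeed, adjoin to each set in the $i$th collection for $A$ the sets in the $i$th collection for $A'$ at distance less than $\eps'$ from it, and keep the remaining sets as they are.

By bounded geometry, there is an $N$ such that every leaf is covered by unit balls that fall into $N$ classes, with balls in the same class at distance at least $1$. Set $\delta_1=1$, $\delta_{i+1}=\eps(\delta_i)/5$ and $\eps=\eps(\delta_N)$. The part of $B_\eps$ lying in balls of the $i$th class has property $P(\delta_i,\eps(\delta_i))$. Merging the classes one at a time, we find that the intersection of $B_\eps$ with any leaf has property $P(2,\eps)$.

Now fix a leaf, a closed ball in it, and a time $T$. The points $v$ of the ball with $\ph_tv\in B_\eps$ for all $t\ge T$ form a compact set. Thickening the above covers by $\eps/3$ and pulling them back by $\ph_t$, we obtain open covers of this set of multiplicity at most $m+1$ and mesh at most $3e^{-t}$. Its dimension is therefore at most $m$. The endpoints of countably many such sets cover all but at most one point of $\cR(B)$, and the lemma follows from the countable sum theorem \cite[Thm.~III 2]{HW}.
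\end{proof}

\subsection{Invariant manifolds and closed orbits}\label{ssec:boxes}

For the rest of this section, $V\subset\cV_k$ is a nonempty invariant embedded submanifold on which $p$ is an immersion. We allow $k=1$, and we do not assume that $V$ is closed. Lengths and angles in $V$ are measured in $T^1M$.

Let $E^s_V$ and $E^u_V$ be the preimages of $E^s$ and $E^u$ in $TV$. Their dimensions are invariant and upper semicontinuous. Let $j$ be the minimum of $\dim E^s_V$, let $U\subset V$ be the open invariant set where it is attained, and set
\[
e=\dim V-1-j.
\]
A \emph{transversal} is a compact $C^1$ disc of dimension $e$ in $U$ whose tangent spaces are complementary to $E^s_V\oplus\R\Xi$. As $t\to+\infty$, the flow stretches a transversal by a factor tending to infinity, and the angle between its tangent vectors and $E^u$ tends uniformly to zero.

We say that $w\in U$ \emph{returns} if its forward orbit accumulates at a point $w_\infty$ of $V$. By Lemma~\ref{lem:linear}\eqref{lin:limit}, we then have $w_\infty\in U$, and $T_{w_\infty}V$ is split. Near a lift of $w_\infty$, choose coordinates $(x,y,\tau)\in\R^j\times\R^e\times\R$ on $\wt V$ in which $\Xi=\partial_\tau$ and the first two factors are tangent at the origin to $E^s_V$ and $E^u_V$. For small $r$, the pairs with $|x|,|y|\le r$ parametrize a compact set of orbits, the \emph{box}, which projects injectively to the space of oriented geodesics of $X$.

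An \emph{$s$-graph} is the graph in the box of a $\frac1{10}$-Lipschitz function $y=y(x)$ on the ball $|x|\le r$ with $|y(0)|\le r/10$. A \emph{$u$-graph} is defined in the same way with $x$ and $y$ exchanged, and is required to be $C^1$. By the contraction principle, each $s$-graph meets each $u$-graph in one point, and there $|x|,|y|\le r/2$.

\begin{lemma}\label{lem:box}
If $r$ is small enough, then the lift of $w_\infty$ has a neighborhood $\cO$ in $\wt V$ with the following properties.
\begin{enumerate}
\item For each $w\in\cO$ there is an $s$-graph, every orbit of which can be reached from $w$ by a path of length at most $1$ tangent to $E^s_V$.\label{box:s}
\item Suppose that $w$ is an interior point of a transversal $\Sigma$, that $t$ is sufficiently large, and that $\gam\ph_tw\in\cO$ for some $\gam\in\Gam$. Then the orbits through $\gam\Sigma$ include a $u$-graph. The lower bound on $t$ is uniform when $\Sigma$ is a $u$-graph, placed in $\{\tau=0\}$, and $w$ has $|y|\le r/2$.\label{box:u}
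\end{enumerate}
\end{lemma}

\begin{proof}
A unit vector that is close to both $T_{w_\infty}V$ and $E^s(w_\infty)$ is close to their intersection, and likewise for $E^u$.

The distribution $E^s_V$ is continuous on $U$ and nearly parallel to the $x$-plane near $w_\infty$. By Peano's theorem, any segment in the $x$-ball starting below $w$ lifts to a path from $w$ tangent to $E^s_V$. These paths project into the local stable leaf of $p(w)$. Local stable leaves are uniformly $C^1$, so the secants joining two points on these paths are close to both $E^s(w_\infty)$ and $T_{w_\infty}V$. The endpoints of the paths therefore form an $s$-graph. This proves \eqref{box:s}.

For \eqref{box:u}, the tangent spaces of $\gam\ph_t\Sigma$ are close to $E^u$, so near $w_\infty$ they are close to the $y$-plane. The distance within $\gam\ph_t\Sigma$ from $\gam\ph_tw$ to the boundary is large. Hence segments in the $y$-ball starting below $\gam\ph_tw$ lift to $\gam\ph_t\Sigma$, and the lifts form a $u$-graph. Only the angle between $\Sigma$ and $E^s\oplus\R\Xi$ and the distance from $w$ to $\partial\Sigma$ enter into the choice of $t$.
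\end{proof}

\begin{lemma}\label{lem:return}
Suppose that $w\in\wt U$ returns.
\begin{enumerate}
\item Any point $w'$ joined to $w$ by a path tangent to $E^s_V$ is asymptotic to $w$.\label{ret:asym}
\item The set $U$ contains a closed orbit.\label{ret:closed}
\end{enumerate}
\end{lemma}

\begin{proof}
The length of the path tends to zero under the flow. Near $w_\infty$, lengths in $\cV_k$ and in $T^1M$ are comparable along $V$, so $d(\ph_tw,\ph_tw')\to0$ along the return times. If $w''$ is the point over $p(w')$ asymptotic to $w$, then the distance in the fiber between $\ph_tw'$ and $\ph_tw''$ is constant and has limit inferior zero. Thus $w'=w''$, which proves \eqref{ret:asym}.

For \eqref{ret:closed}, move $w$ along its orbit and by $\Gam$ so that both $w$ and $\gam\ph_Tw$ lie well inside $\cO$, where $T$ is very large and $\gam\in\Gam$. Any $u$-graph $\Sigma$ meets the $s$-graph of $w$. By Lemma~\ref{lem:box}\eqref{box:s}, the point of intersection is carried into $\cO$ by $\gam\ph_t$ for some $t$ close to $T$. By Lemma~\ref{lem:box}\eqref{box:u}, the set of orbits $\gam\Sigma$ contains a $u$-graph.

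We obtain $u$-graphs with $\Sigma_{i+1}\subset\gam\Sigma_i$. The compact sets $\gam^{-i}\Sigma_i$ are nested, so there is an orbit $o$ such that $\gam^io$ lies in the box for all $i\ge0$. The corresponding geodesics stay in a compact set, so they converge to the axis of $\gam$. Since the box projects injectively, $\gam^io$ converges to an orbit in the box that is fixed by $\gam$.
\end{proof}

\subsection{A sphere at infinity}\label{ssec:sphere}

Let $\cR_V\subset\partial X$ be the set of endpoints $w^+$ of points $w\in\wt U$ that do not return. The map $w\mapsto w^+$ embeds small transversals in $\partial X$. Therefore
\begin{equation}\label{eq:dense}
\dim\cR_V<e\quad\Longrightarrow\quad\text{returning points are dense in }U.
\end{equation}

In that case $U$ contains a closed orbit, which is hyperbolic in $V$ by Lemma~\ref{lem:linear}\eqref{lin:limit}. Let $w_0\in\wt U$ lie over it, let $\eta$ be the backward endpoint of $c_{w_0}$, and let $O\cong\R^e$ be the strong unstable manifold of $w_0$ in $\wt V$. It lies in $\wt U$, since $U$ is open and invariant. It is the increasing union of the images of a small disc under the powers of a map $\gam\ph_T$ that fixes $w_0$ and expands the unstable leaf of $p(w_0)$. Hence $p$ embeds $O$ as a closed subset of this leaf, and
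\[
Y=\{w^+:w\in O\}\cup\{\eta\}
\]
is a topological $e$-sphere in $\partial X$.

\begin{prop}\label{prop:sphere}
Suppose that $e\ge2$ and $\dim\cR_V\le e-2$. Let $\Gam'$ be the set of $\gam\in\Gam$ such that $\gam Y=Y$ and any two points of $O$ and $\gam O$ with the same forward endpoint are asymptotic. Then $\Gam'$ is a subgroup, and $\Gam'\eta$ is dense in $Y$. In particular, every geodesic with both endpoints in $Y$ projects into the closure of $p(V)$.
\end{prop}

\begin{proof}
Since being asymptotic is a closed equivalence relation, $\Gam'$ is a subgroup. We claim that $\gam\in\Gam'$ as soon as one point $w\in O$ with $w^+\notin\cR_V$ is asymptotic to a point of $\gam O$. Set
\[
O^*=\{w\in O: w^+\notin\cR_V\cup\{\gam\eta\}\}.
\]
This is the complement in $\R^e$ of a set of dimension at most $e-2$, so it is dense and connected \cite[Thm.~IV 4]{HW}. All of its points return. Let $A\subset O^*$ be the nonempty set of points asymptotic to a point of $\gam O$.

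The set $A$ is closed in $O^*$. Indeed, if $w_n\in A$ tends to $w\in O^*$, then the corresponding points $w_n'\in\gam O$ have endpoints tending to $w^+\ne\gam\eta$. Hence they converge in $\gam O$, and the limit is asymptotic to $w$.

The set $A$ is also open in $O^*$. Suppose that $w\in A$ is asymptotic to $w'\in\gam O$, and take $\cO$ at a point to which $w$ returns. Since $V$ is embedded, there are arbitrarily large $t$ and elements $\gam_t\in\Gam$ such that both $\gam_t\ph_tw$ and $\gam_t\ph_{t+\tau}w'$ lie in $\cO$. Fix such a $t$, large enough that the orbits through $\gam_t\gam O$ include a $u$-graph. If $w_1\in O^*$ is close to $w$, then $\gam_t\ph_tw_1\in\cO$, and its $s$-graph meets this $u$-graph. Lemma~\ref{lem:return}\eqref{ret:asym} shows that $w_1\in A$.

Thus $A=O^*$. Passing to closures gives $Y\subset\gam Y$, with asymptotic points over each common endpoint. As $Y$ and $\gam Y$ are spheres of the same dimension, they are equal. This proves the claim.

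Now take any $w\in O$ with $w^+\notin\cR_V$, and choose $t_n\to\infty$ and $\gam_n\in\Gam$ such that $\gam_n\ph_{t_n}w$ converges in $\wt V$. For large $m$ and $n$, the orbits through $\gam_mO$ include a $u$-graph, which meets the $s$-graph of $\gam_n\ph_{t_n}w$. By Lemma~\ref{lem:return}\eqref{ret:asym} and the claim, $\gam_n^{-1}\gam_m\in\Gam'$. Fixing $m$ and letting $n\to\infty$, we see that $w^+$ is in the limit set of $\Gam'$. Hence the limit set contains $Y$. So $\Gam'$ is nonelementary, and the closure of each of its orbits in $\partial X$ contains $Y$. The last statement follows because $\gam O$ contains a point over the geodesic from $\gam\eta$ to each other point of $Y$.
\end{proof}

\section{The proof of Theorem~\ref{thm:invariant}}\label{sec:invariant}

We prove part \eqref{inv:split} by induction on dimension. The inductive hypothesis is used through the following lemma.

\begin{lemma}\label{lem:small}
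Let $B\subset T^1M$ be a compact invariant subanalytic set with $\dim B\le2m+2$. If Theorem~\ref{thm:invariant}\eqref{inv:split} holds in dimensions at most $\dim B$, then $\dim\cR(B)\le m$.
\end{lemma}

\begin{proof}
By (S2), $B$ is a finite union of invariant subanalytic submanifolds. Their tangent spaces meet $E^u$ in dimension at most $m$. By the implicit function theorem, their intersections with an unstable leaf are locally contained in manifolds of dimension at most $m$. The countable sum theorem shows that Lemma~\ref{lem:width} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Let $\dim\Lambda=D+1$ and $V=\Lambda^{\reg}$, and use the notation of \S\ref{ssec:boxes}, so that $j+e=D$. For \eqref{inv:split} it suffices to prove that $j\ge D/2$, since reversing the flow gives the same lower bound for $\dim E^u_V$.

There is nothing to prove if $D=0$. The case $D=1$ does not occur. Indeed, the sum of the Jacobians of $\ph_t$ and $\ph_{-t}$ on $V$ would tend to infinity at every point, while its integral is twice the finite area of $V$, contradicting Fatou's lemma. So let $D\ge2$, and assume for a contradiction that $e>D/2$. In particular $e\ge2$.

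The frontier $A=\ol V\ssm V$ is compact, invariant and subanalytic of dimension at most $D$. If $\dim A=D$, let $S$ be the interior in $A^{\reg}$ of the set where Whitney's conditions hold for $(V,A^{\reg})$. Otherwise let $S$ be empty. Then $B=A\ssm S$ is compact, invariant and subanalytic, and $\dim B\le D-1\le 2e-2$.

We claim that the forward orbit of a point $w\in U$ cannot accumulate on $S$. Suppose that $\ph_{t_n}w\to b\in S$, and let $\Sigma$ be a transversal with $w$ in its interior. For a small fixed $r$ and large $n$, the intrinsic ball $\Sigma_n$ of radius $r$ about $\ph_{t_n}w$ in $\ph_{t_n}\Sigma$ is compact and does not reach the boundary. Its tangent spaces are $e$-dimensional and close to $E^u(b)$. By induction,
\[
\dim(T_bS\cap E^u)=(D-1)/2<e.
\]
Hence each tangent space of $\Sigma_n$ contains a unit vector at distance at least $\theta$ from $T_bS$, where $\theta>0$ depends only on $b$.

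Let $h$ be the distance to $S$ in a chart at $b$. Since $\dim V=\dim S+1$, Whitney's conditions imply that $T_xV$ is as close as we like to $T_bS\oplus\R\nabla h(x)$ when $x\in V$ is near $b$. The gradient of $h|_{\Sigma_n}$ therefore has length at least some $\theta'>0$ independent of $n$. Following it downward from the center, we reach a zero of $h$ within $\Sigma_n$ once $h(\ph_{t_n}w)<\theta'r$. This is impossible because $\Sigma_n\subset V$, and the claim follows.

By the claim, $\cR_V\subset\cR(B)$. Lemma~\ref{lem:small} gives $\dim\cR_V\le e-2$, so Proposition~\ref{prop:sphere} applies. The unit vectors tangent to geodesics with both endpoints in $Y$ form a topological manifold of dimension $2e+1$ lying over $\ol V$. Thus $2e\le D$. This contradiction proves \eqref{inv:split}.

For \eqref{inv:closed}, we now know that $\dim V=2e+1$ and $U=V$. Since $\dim A\le2e$, Lemma~\ref{lem:small} gives $\dim\cR_V\le e-1$. By \eqref{eq:dense} and Lemma~\ref{lem:return}\eqref{ret:closed}, there is a closed orbit in $V\subset\Lambda$.
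\end{proof}

We record the two forms in which the theorem will be used.

\begin{cor}\label{cor:immersed}
Let $V\subset\cV_k$ be a nonempty invariant subanalytic submanifold on which $p$ is an immersion. Then $\dim V=2e+1$, the spaces $E^s_V$ and $E^u_V$ have dimension $e$ everywhere, and returning points are dense. If $\dim(\ol V\ssm V)\le\dim V-3$, then $\dim\cR_V\le e-2$.
\end{cor}

\begin{proof}
The points of $V$ lying over $p(V)^{\reg}$ are dense, and Theorem~\ref{thm:invariant} gives the dimensions of $E^s_V$ and $E^u_V$ there. By semicontinuity both dimensions are at least $e$ everywhere, and hence equal to $e$. The rest follows from \eqref{eq:dense} and Lemma~\ref{lem:small}, applied to $p(\ol V\ssm V)$.
\end{proof}

\begin{cor}\label{cor:principle}
Let $A$ be an invariant subanalytic subset of $\cV_k$ or $\cF_k$. An invariant subanalytic condition that holds at all recurrent points of $A$ holds on all of $A$.
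\end{cor}

\begin{proof}
Otherwise the set where the condition fails projects to a nonempty invariant subanalytic subset of $T^1M$. It then contains a point over a closed orbit, and such a point is recurrent.
\end{proof}

\section{The proof of Theorem~\ref{thm:families}\eqref{fam:no}}\label{sec:norot}

Let $Z$ be a family without rotations, of dimension $k+d$ with $d>0$. The statement is trivial for $k=2$, so assume $k\ge3$. Set $V=T^1Z$, and let $V^\circ$ be the open dense subset where $K_w=0$. Corollary~\ref{cor:immersed} applies to $V^\circ$. It shows that $d$ is even and $e=k-1+d/2$. Our aim is to verify the hypothesis of Proposition~\ref{prop:sphere} for $V$.

\begin{lemma}\label{lem:limitF}
Suppose that members $L_n$ of $Z$ converge to a geodesic subspace $L$, and that $F_{L_n}$ converges to $F\subset E_L$. Set $F(\xi)=F\cap E_L(\xi)$. Then $\dim F(\xi)=d/2$ for every $\xi\in\partial L$, and $F=F(\xi)\oplus F(\xi')$ for $\xi\ne\xi'$. Moreover, $F(\xi)$ contains every element of $F$ that is bounded along a ray to $\xi$, and no nonzero element of $F$ vanishes along a geodesic.
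\end{lemma}

\begin{proof}
First let $w\in V^\circ$ be a returning point, tangent to a member $L'$. Since $\dim E^s_V=k-1+d/2$, the elements of $F_{L'}$ that restrict to stable Jacobi fields along $c_w$ form a space of dimension $d/2$. On compact subsets of $V^\circ$, the norm $\|f\|$ is comparable to $|f|+|\nabla_vf|$. For these elements it therefore tends to zero along the return times. By Lemma~\ref{lem:strong} they lie in $E_{L'}(w^+)$.

Returning points are dense in $V$, so Lemma~\ref{lem:strong} gives $\dim F(\xi)\ge d/2$ for all $\xi$. It also gives $F(\xi)\cap F(\xi')=0$, which proves the first two statements. Along the geodesic from $\xi'$ to $\xi$, nonzero elements of $F(\xi)$ and $F(\xi')$ restrict to nonzero stable and unstable Jacobi fields, respectively. The remaining statements follow.
\end{proof}

Taking a constant sequence, we see that $V^\circ=V$. Note also that $\xi\mapsto F(\xi)$ is continuous, because it has closed graph and constant dimension.

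\begin{lemma}\label{lem:frontier}
The set $\ol Z\ssm Z$ is empty or has dimension at most $\dim Z-4$.
\end{lemma}

\begin{proof}
Suppose that it is nonempty. By Lemma~\ref{lem:strata}, a component $Z'$ of $(\ol Z\ssm Z)^{\reg}$ is a family, of dimension $k+d'$ with $d'<d$. Choose a point of $Z'$ at which Whitney's conditions hold for $(Z,Z')$, and let $L$ be the member through it. The space $F'\subset E_L$ tangent to $Z'$ is then contained in a limit $F$ as in Lemma~\ref{lem:limitF}.

It follows that the open subset of $T^1Z'$ where $p$ is an immersion contains the image of $T^1L$. Applying Corollary~\ref{cor:immersed} to this subset, we find that $d'$ is even and $\dim(F'\cap F(\xi))=d'/2$ for all $\xi\in\partial L$. If $d-d'=2$, then the images of the spaces $F(\xi)$ in $F/F'$ are lines, and any two of them span. This gives a continuous injection of $\partial L\cong S^{k-1}$ into a projective line, which is impossible for $k\ge3$.
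\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}\eqref{fam:no}]
By Lemma~\ref{lem:frontier} and Corollary~\ref{cor:immersed}, Proposition~\ref{prop:sphere} applies to $V$. Choose $\gam\in\Gam'$ with $\eta'=\gam\eta\neq\eta$.

If $w'\in\gam O$ is tangent to the member $L$, then the strong unstable leaf of $w'$ in $T^1L$ lies in $\gam O$. Hence $\eta'\in\partial L\subset Y$. Since $w'\mapsto(w')^+$ is injective on $\gam O$, the sets $\partial L\ssm\{\eta'\}$ obtained in this way partition $Y\ssm\{\eta'\}$. There is more than one of them because $e>k-1$. We can therefore choose $L$ with $\eta\notin\partial L$.

Fix $x\in L$. For $\zeta\in\partial L$, let $w_L(\zeta)\in\wt V$ be the point over $x$ that is tangent to $L$ and has endpoint $\zeta$, and let $w_O(\zeta)$ be the point of $O$ with endpoint $\zeta$. Both maps are continuous on all of $\partial L$. For $\zeta\ne\eta'$, the point of $\gam O$ with endpoint $\zeta$ is asymptotic to $w_L(\zeta)$, because both are tangent to $L$. It is asymptotic to $w_O(\zeta)$ because $\gam\in\Gam'$. By continuity, $w_L(\zeta)$ and $w_O(\zeta)$ are asymptotic for every $\zeta\in\partial L$.

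For large $t$, the maps $\zeta\mapsto\ph_tw_L(\zeta)$ and $\zeta\mapsto\ph_{t+\tau(\zeta)}w_O(\zeta)$ are therefore uniformly close. Hence $w_L$ and $w_O$ are homotopic in $\wt\cV_k$. As $O$ is contractible, $w_L$ is null-homotopic. Now consider the vector bundle over $\wt\cV_k$ with fiber $\Pi\cap v^\perp$ at $(v,\Pi)$. Its pullback by $w_L$ is the tangent bundle of the unit sphere in $T_xL$. So $S^{k-1}$ is parallelizable, and $k\in\{4,8\}$ by the theorem of Bott--Milnor and Kervaire \cite{BottMilnor,Kervaire}.

Finally, fix distinct $\xi,\xi'\in\partial L$ and a nonzero $f\in F_L(\xi)$. For $\zeta\ne\xi'$, the space $F_L(\zeta)$ is the graph of a linear map $T_\zeta:F_L(\xi)\to F_L(\xi')$. These graphs meet only at zero, so $\zeta\mapsto T_\zeta f$ is a continuous injection $\R^{k-1}\to\R^{d/2}$. Thus $e\ge2k-2$. Since $V$ immerses in $T^1M$, we get $\dim M\ge e+1\ge2k-1$.
\end{proof}

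\section{The proof of Theorem~\ref{thm:families}\eqref{fam:yes}}\label{sec:rot}

Let $Z$ be a family with rotations and set $V=T^1Z$. Let $V^\circ\subset V$ be the open dense invariant set where $\dim K_w$ is minimal. Over $V^\circ$ the spaces $K_w$ form a nonzero analytic bundle. If $f\in K_w$, then $\nabla f$ is parallel along $c_w$ by \eqref{eq:jet}. Thus $|\nabla f|^2$ defines an inner product on $K_w$ that depends only on the geodesic.

\subsection{The members are symmetric}\label{ssec:killing}

\begin{lemma}\label{lem:symmetric}
Every member of $Z$ is a symmetric space.
\end{lemma}

\begin{proof}
For $f_1,f_2\in F_L$, define a $1$-form on $L$ by
\[
\Omega(f_1,f_2)(v)=\langle\nabla_vf_1,f_2\rangle-\langle f_1,\nabla_vf_2\rangle.
\]
Its value on the velocity of a geodesic is a Wronskian of Jacobi fields, and so is constant. Hence $\Omega(f_1,f_2)$ is dual to a Killing field on $L$.

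These fields are not all zero. Take $w\in\wt V^\circ$ based at $x\in L$, a nonzero $f\in K_w$, and $z\in T_xL$ with $\nabla_zf\ne0$. Choose a curve $w_s$ through $w$ in $T^1L$ whose base point $x_s$ has initial velocity $z$, and a smooth curve $f_s\in K_{w_s}$ with $f_0=f$. Differentiating $f_s(x_s)=0$ shows that the derivative $\dot f\in F_L$ satisfies $\dot f(x)=-\nabla_zf$. Hence $\Omega(f,\dot f)(z)=-|\nabla_zf|^2\neq0$.

For $w=(v,\Pi)\in V$, let $\cH_w\subset T_v(T^1M)$ be the span of the restrictions of these Killing fields to $c_w$. This is the image of an analytic bundle map, and it is invariant under the flow. Let $V_1$ be the set where $\cH_w$ has maximal dimension and is not contained in the contact hyperplane $E^s\oplus E^u$. It is the complement of a proper analytic subset of $V$. At a recurrent point of $V_1$, Lemma~\ref{lem:linear}\eqref{lin:limit} shows that $\cH_w$ is split, so $\Xi\in\cH_w$. By Corollary~\ref{cor:principle}, this holds on all of $V_1$.

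If $T^1L$ meets $\wt V_1$, then it does so in a dense set. A dense set of geodesics in $L$ is then translated by one-parameter groups of isometries. So the isometry group of $L$ is nondiscrete, and it satisfies the duality condition, that is, every unit vector is nonwandering modulo this group. An irreducible Hadamard manifold with these two properties is symmetric, by a theorem of Eberlein \cite{Eberlein}. Every member is a limit of members of this kind, and the lemma follows.
\end{proof}

\subsection{The span of the rotations}\label{ssec:module}

For $w\in\wt V^\circ$ tangent to $L$, let $W_w\subset F_L$ be the span of the spaces $K_{w'}$, where $w'$ ranges over a sufficiently small neighborhood of $w$ in $T^1L$. By analyticity, $W_w$ is locally constant along $T^1L$, and it is spanned by the derivatives along $T^1L$ of local sections of $K$. Let $V'\subset V^\circ$ be the open dense invariant set where $\dim W_w$ is locally constant. Over $V'$, the spaces $W_w$ form an analytic bundle.

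Locally, $W$ is a distribution on the manifold of members. Let $\cE\subset TV'$ be its preimage, and let
\[
\beta:\textstyle\bigwedge^2W\to F_L/W
\]
be the tensor induced by the Lie bracket. It is locally constant along $T^1L$. We will show that $\beta=0$, and that integral manifolds of $\cE$ project to the subspaces we are looking for.

Fix a member $L_0$ and a geodesic $c_0$ in it. Let $\fh$ be the simple Lie algebra of Killing fields on $L_0$ and let $H$ be the corresponding simply connected group. Let $a_t=\exp(ta)$ be the transvections along $c_0$. Eigenvalues of $a$ will be called \emph{weights}. Then $\fh=\mathfrak n^-\oplus\mathfrak z\oplus\mathfrak n^+$, where $\mathfrak z$ centralizes $a$ and preserves $c_0$, and the weights of $\mathfrak n^+$ are $\alpha>0$ and possibly $2\alpha$.

Let $P$ be the set of isometries $\iota$ from $L_0$ onto members of $Z$ that carry $\dot c_0(0)$ into $\wt V'$. Modulo $\Gam$, evaluation on a fixed frame identifies $P$ with an invariant subanalytic subset of $\cF_k$, and the flow is given by $\iota\mapsto\iota a_t$. For $\iota\in P$ we write $L$, $c$, $K$ and $W$ for the associated member, geodesic, and subspaces of $F_L$.

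For $h\in H$ with $\iota h\in P$, set
\[
Q_\iota(h)=\sum_i f_i\otimes f_i\in\Sym^2F_L,
\]
where $(f_i)$ is an orthonormal basis of the space $K$ associated with $\iota h$. This function is analytic near the identity and is annihilated by $\mathfrak z$, acting by left invariant vector fields. Call a representation of $H$ on $W$ \emph{adapted} to $\iota$ if $Q_\iota(h)=h\cdot Q_\iota(1)$ for all $h$ near the identity.

\begin{lemma}\label{lem:adapted}
Each $\iota\in P$ has an adapted representation.
\end{lemma}

\begin{proof}
For $u$ in the enveloping algebra $U(\fh)$, set $\phi_\iota(u)=(uQ_\iota)(1)\in\Sym^2W$. This is continuous and subanalytic in $\iota$. If $u$ has weight $\lambda$, then $\phi_{\iota a_t}(u)=e^{\lambda t}\phi_\iota(u)$. When $\iota$ is recurrent, the left side has bounded norm at $c(t)$ along return times in both directions. By \eqref{eq:jet}, this forces $\phi_\iota(u)=0$ if $|\lambda|>2C$. By Corollary~\ref{cor:principle}, the same is then true for all $\iota\in P$.

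Thus $\phi_\iota$ factors through the quotient $\cM$ of $U(\fh)$ by the left ideal generated by $\mathfrak z$ and the elements of weight $|\lambda|>2C$. The Poincar\'e--Birkhoff--Witt decomposition $U(\fh)=U(\mathfrak n^-)U(\mathfrak n^+)U(\mathfrak z)$ shows that $\cM$ is finite dimensional, with weights in $\Z\alpha$. The derivative of $h\mapsto\phi_{\iota h}(u)$ along $b\in\fh$ is $\phi_{\iota h}(bu)$. Hence
\begin{equation}\label{eq:equivariant}
\phi_{\iota h}=\phi_\iota\circ h
\end{equation}
for $h$ in the identity component of $\{h:\iota h\in P\}$, which contains every $a_t$. In particular, a representation is adapted if and only if it makes $\phi_\iota:\cM\to\Sym^2W$ equivariant.

We claim that for each $\iota$ there is $\sigma\in\mathfrak{gl}(W)$ with $\sigma\cdot\phi_\iota=\phi_\iota\circ a$. This condition is invariant and subanalytic, so we may assume that $\iota$ is recurrent. Then there are $t_n\to\infty$ and $g_n\in\GL(W)$ with $g_n\cdot\phi_\iota\circ a_{t_n}\to\phi_\iota$. We now use the familiar combination of recurrence with the local closedness of algebraic orbits \cite[Ch.~3]{Zimmer}. The group $\GL(W)\times\{a_t\}$ acts algebraically on $\Hom(\cM,\Sym^2W)$, so the orbit of $\phi_\iota$ is homeomorphic to the quotient by its stabilizer. The stabilizer therefore has unbounded projection to $\{a_t\}$. It has finitely many components, so its Lie algebra projects onto $\R a$. This proves the claim.

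Apply the claim to $\iota h$ for all $h$ near the identity. The elements $\Ad(h)a$ span $\fh$, so the Lie algebra
\[
\{(\sigma,b)\in\mathfrak{gl}(W)\oplus\fh:\sigma\cdot\phi_\iota=\phi_\iota\circ b\}
\]
projects onto $\fh$. By Levi's theorem the projection has a section, and this is an adapted representation.
\end{proof}

By \eqref{eq:equivariant}, conjugating a representation adapted to $\iota$ by $h$ gives one adapted to $\iota h$, and $hK$ is the space of elements of $F_L$ vanishing along $\iota hc_0$. Here $h$ ranges over the set in \eqref{eq:equivariant}. In particular, $K$ generates $W$ under $H$.

\begin{lemma}\label{lem:zero}
For each $\iota\in P$ and each adapted representation, the zero weight space of $W$ is $K$, and $\beta$ vanishes on the zero weight space of $\bigwedge^2W$.
\end{lemma}

\begin{proof}
The statement is an invariant subanalytic condition on $\iota$, so we may assume that $\iota$ is recurrent. Since $a_t$ fixes $Q_\iota(1)$, it acts isometrically on $K$. It is also diagonalizable with positive eigenvalues, so $K$ has weight zero.

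Fix a compact neighborhood of the identity in $H$, and integrate $\phi_\iota(h\cdot1)=h\cdot Q_\iota(1)$ over it. The result is a positive definite element of $\Sym^2W$, so it defines a norm $|\cdot|_\iota$ on $W$. This norm is continuous in $\iota$, and \eqref{eq:equivariant} gives $|f|_{\iota a_t}=|a_{-t}f|_\iota$. Along the return times, $|\cdot|_{\iota a_t}$ is comparable to $\|\cdot\|_{c(t)}$.

If $f\in W$ has weight zero, it follows that $\|f\|_{c(t)}$ is bounded along return times in both directions. By convexity $f$ is bounded along $c$, so it vanishes there and lies in $K$.

Similarly, suppose that $\psi\in\bigwedge^2W$ has weight zero, and write $\beta(\psi)=f+W$. Since $\beta$ is continuous, the distance from $f$ to $W$ in the norm $\|\cdot\|_{c(t)}$ is bounded along return times in both directions. The space $W|_c$ of restrictions to $c$ is split, by recurrence and Lemma~\ref{lem:linear}\eqref{lin:limit}. Lemma~\ref{lem:linear}\eqref{lin:quot} now gives $f|_c\in W|_c$. As $K\subset W$, we conclude that $f\in W$.
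\end{proof}

\subsection{Construction of the larger subspace}\label{ssec:larger}

\begin{lemma}\label{lem:sl2}
The distribution $\cE$ is integrable. For each $w\in V'$ there are linearly independent parallel normal fields $\eps_1,\dots,\eps_m$ along $c=c_w$, with $m\geq1$, and numbers $\lambda_i>0$, such that the fields $e^{\pm\lambda_it}\eps_i$ form a basis of $W|_c$.
\end{lemma}

\begin{proof}
Choose $L_0$ and $\iota\in P$ so that $\iota$ lies over $w$, and fix an adapted representation. Let $\fs\cong\mathfrak{sl}_2(\R)$ be spanned by $a$, a vector $n^+\in\fh$ of weight $\alpha$, and its image $n^-$ under the Cartan involution at $c_0(0)$. Then $n^++n^-$ generates a group $\Theta$ that fixes $c_0(0)$. Since $K$ generates $W$, all weights of $W$ and $\bigwedge^2W$ lie in $\Z\alpha$. Every irreducible $\fs$-summand of these spaces therefore has odd dimension and contains a nonzero vector of weight zero.

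By Lemma~\ref{lem:zero}, applied to $\iota h$ for $h$ near the identity, $\beta$ vanishes on all small translates of the zero weight space of $\bigwedge^2W$. These span an $H$-submodule, which must be everything. Thus $\beta=0$ and $\cE$ is integrable.

Now consider an irreducible $\fs$-summand of $W$ of dimension $2q+1$, with weight vectors $f_{-q},\dots,f_q$. We have $f_0\in K$ by Lemma~\ref{lem:zero}. Let $I$ be the span of the orbit $\Theta f_0$. The Weyl element $\omega\in\Theta$ exchanges opposite weights and multiplies $f_0$ by a sign, so $I$ lies in an eigenspace of $\omega$ of dimension $q+1$. On the other hand, for $0\le i\le q$ the component of highest weight of $(n^++n^-)^if_0$ is a nonzero multiple of $f_i$. So $I$ is the whole eigenspace. After rescaling, $f_i-f_{-i}\in I$ for $1\le i\le q$.

For fixed $t$ and small $\vartheta\in\Theta$, the field $a_t\vartheta f_0$ vanishes along a geodesic through $c(t)$. Hence every element of $a_tI$ vanishes at $c(t)$. With $\lambda=i\alpha$, this gives
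\[
e^{\lambda t}f_i(c(t))=e^{-\lambda t}f_{-i}(c(t)).
\]
Call this field $\eps(t)$. Both $e^{\lambda t}\eps$ and $e^{-\lambda t}\eps$ are Jacobi fields, and subtracting their Jacobi equations shows that $\eps$ is parallel.

Collecting these fields over all summands gives the stated basis of $W|_c\cong W/K$. A linear relation among the $\eps_i$ would give a nonzero stable Jacobi field with a zero, so they are independent. Finally, $m\ge1$, since if $W=K$ then the elements of $K$ would vanish on an open subset of $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}\eqref{fam:yes}]
Let $w=(v,\Pi)\in\wt V'$ be tangent to $L$, and let $\mathcal L$ be a small integral manifold of $\cE$ through $w$. By Lemma~\ref{lem:sl2}, the projection $\mathcal L\to X$ has constant rank $k+m$. Its image is therefore an analytic submanifold $N$, whose tangent space at the base point of $w$ is spanned by $\Pi$ and the vectors $\eps_i$.

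The map $p$ sends $\mathcal L$ to $T^1N$, and it has rank
\[
(2k-1)+2m=\dim T^1N.
\]
So $p(\mathcal L)$ is open in $T^1N$. The flow is tangent to $\cE$, so each vector in $p(\mathcal L)$ is tangent to a geodesic that stays in $N$ for a short time. The second fundamental form of $N$ thus vanishes on an open set of unit vectors, and hence identically. By analyticity, $N$ is an open subset of a geodesic subspace $\wh L$ of dimension $k+m$ containing $L$.

For $v'\in p(\mathcal L)$, the Jacobi operator of $\wh L$ is parallel along $c_{v'}$. This holds on directions tangent to the corresponding member by Lemma~\ref{lem:symmetric}, and on the remaining directions by Lemma~\ref{lem:sl2}. By analyticity, $(\nabla_{v'}R)(\cdot,v')v'=0$ on $T\wh L$ for all $v'\in T^1\wh L$. This classical condition implies that $\wh L$ is symmetric \cite[Ch.~2]{Besse}.

Finally, $V'$ is dense in $V$, and a limit of symmetric geodesic subspaces is again one. Hence every member of $Z$ is properly contained in a symmetric geodesic subspace.
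\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:closure}}\label{sec:main}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
By Lemma~\ref{lem:strata}, the sets $\cP_k$ for $2\le k\le\dim M$ are unions of finitely many families. A trivial family is a single leaf, namely the quotient of a geodesic subspace by its stabilizer. It has finite volume by (S1). It is also complete, with injectivity radius at least that of $M$, so it is compact. Let $N_1,\dots,N_r$ be the closed geodesic submanifolds obtained from the trivial families. One of them is $M$.

We argue by descending induction on $\dim L$. If $L$ is a member of a trivial family, the first alternative holds. If it is a member of a nontrivial family without rotations, the third holds by Theorem~\ref{thm:families}\eqref{fam:no}. Otherwise $L$ is properly contained in a symmetric geodesic subspace $\wh L$, by Theorem~\ref{thm:families}\eqref{fam:yes}. If $\wh L$ satisfies the first or second alternative, then $L$ satisfies the second. If $\wh L$ satisfies the third, then so does $L$.
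\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The third alternative in Corollary~\ref{cor:finite} is impossible in dimensions at least $9$. Choose one of the given maximal submanifolds that differs from $N_1,\dots,N_r$. It is properly contained in a locally symmetric $N_i$, and maximality forces $N_i=M$. Thus $M$ is locally symmetric of rank one. It is arithmetic by \cite[Thm.~1.1]{BFMS1} in the real hyperbolic case, by \cite[Thm.~1.1]{BFMS2} in the complex hyperbolic case, and by \cite{Corlette,GS} in the remaining cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
Geodesic subspaces of symmetric spaces are symmetric, so the last statement follows from Corollary~\ref{cor:finite}. If $L$ is not periodic, the same corollary places it in a periodic symmetric subspace $L_1$. Let $G$ be the identity component of the isometry group of $L_1$, let $\Delta<G$ be the cocompact lattice coming from $\Gam$, and let $H<G$ be the group generated by transvections of $L$.

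The group $H$ is generated by unipotent elements. By Ratner's theorem \cite{Ratner}, the closure of $\Delta H$ is $\Delta S$ for a closed connected subgroup $S\supset H$ in which $\Delta\cap S$ is a cocompact lattice. Since $S$ fixes no point of $L_1\cup\partial L_1$, it is reductive with one noncompact simple factor. It therefore acts transitively on the geodesic subspace $L_2\subset L_1$ bounded by its limit set. We have $L\subset L_2$, and the image of $L_2$ is the closure of the image of $L$.
\end{proof}

\section{Examples and final comments}\label{sec:final}

\subsection{A negatively curved vector bundle}\label{ssec:bundle}

Let $\K$ be the quaternions or the octonions, let $k=\dim_\R\K$, and let $\mathbf H$ be the hyperbolic plane over $\K$. Each $\K$-line $\ell\subset\mathbf H$ is the fixed set of an isometric involution $\sigma_\ell$. At a point $x\in\ell$, the derivative $y_\ell(x)$ of $\sigma_\ell$ is a symmetric endomorphism of $T_x\mathbf H$. As $\ell$ ranges over the lines through $x$, these endomorphisms form the unit sphere of a $(k+1)$-dimensional space $\nu_x$, in which $yy'+y'y=2\langle y,y'\rangle$. The spaces $\nu_x$ form a parallel subbundle $\nu$ of $\mathrm{End}(T\mathbf H)$, and $y_\ell$ is parallel along $\ell$. The Clifford relation shows that the fixed set of $\sigma_\ell$ in the total space of $\nu$ is
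\begin{equation}\label{eq:fixed}
\{s\,y_\ell(x):x\in\ell,\ s\in\R\}\cong\ell\times\R.
\end{equation}

Consider the Jordan algebra of $3\times3$ matrices over the standard $\Q(\sqrt2)$-form of $\K$ that are hermitian for $\diag(1,1,-\sqrt2)$. At one real place its automorphism group is the isometry group of $\mathbf H$, and at the other it is compact. A torsion-free arithmetic subgroup therefore gives a closed manifold $N$ covered by $\mathbf H$. Conjugation by $\diag(-1,1,1)$ is a rational involution of the form $\sigma_\ell$. Its centralizer is reductive and anisotropic, so $\ell$ is periodic. Since rational points are dense in the real group, the periodic lines are dense among all lines.

We now regard $\nu$ as a bundle over $N$, with radial function $r$. Choose a large $R$ and a smooth function $b$, with $b''>0$, that equals $\cosh r$ for $r\le R-1$ and $\sinh r$ for $r\ge R$. Using the connection to split the tangent bundle of $\nu$, set
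\[
g_\lambda=\lambda^2b(r)^2g_N+dr^2+\sinh^2(r)\,g_{S^k}.
\]
The following is a variant of a theorem of Anderson \cite{Anderson}.

\begin{lemma}\label{lem:bundle}
For large $\lambda$, the metric $g_\lambda$ has negative curvature.
\end{lemma}

\begin{proof}
Use normal coordinates for $\lambda^2g_N$ and trivialize $\nu$ by radial parallel transport. Then $g_\lambda=g_\infty+\lambda^{-2}g'$, where $g'$ is smooth in all variables including $\lambda^{-1}\in[0,1]$, and $g_\infty$ is the warped product of hyperbolic $(k+1)$-space and $\R^{2k}$ with warping function $b$. Hence the sectional curvature on the compact set of planes over the origin with $r\le R$ has the form $\kappa_\infty+\lambda^{-2}\kappa'$, where $\kappa'$ is continuous in the plane and in $\lambda^{-1}\in[0,1]$.

Since $b$ is strictly convex, the formula of Bishop and O'Neill \cite{BO} gives $\kappa_\infty\le0$, with equality only for planes tangent to the zero section. The zero section is totally geodesic, so on these planes $\kappa'$ is the curvature of $N$, which is negative. By compactness, $g_\lambda$ has negative curvature on $\{r\le R\}$ for large $\lambda$.

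For $r\ge R$ we have $g_\lambda=dr^2+\sinh^2(r)h$, where $h$ is a metric on the unit sphere bundle. Radial planes have curvature $-1$, tangential planes have curvature $(\kappa_h-\cosh^2r)/\sinh^2r$, and the other curvatures are convex combinations of these. So negativity at $r=R$ implies negativity for all $r\ge R$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:sharp}}\label{ssec:sharp}

We close up this bundle using the relative form of Ontaneda's Riemannian hyperbolization, as Nguyen Phan did for hypersurfaces \cite{NP}. The statement we need is established in the proof of \cite[Thm.~A]{Ontaneda}; see also \cite{Belegradek}.

\begin{thm}[Ontaneda]\label{thm:ontaneda}
Let $(\Sigma,h)$ be a closed connected Riemannian manifold that bounds, and suppose that the Whitehead groups of $\pi_1(\Sigma)$ vanish. Then for arbitrarily large $r_1$ there is a compact negatively curved manifold with nonempty boundary, in which each boundary component has a collar isometric to $[r_1,r_1+1)\times\Sigma$ with the metric $dr^2+\sinh^2(r)h$.
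\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The unit sphere bundle of $\nu$ bounds the disc bundle. Its fundamental group is $\pi_1(N)$, whose Whitehead groups vanish by Farrell and Jones \cite{FJ}. Apply Theorem~\ref{thm:ontaneda} with $r_1>R$ and fill in each boundary component with a copy of $\{r\le r_1\}\subset\nu$. We obtain a closed negatively curved manifold $M$ of dimension $3k+1$, which we may take to be connected, containing $N$ as a totally geodesic submanifold.

A closed locally symmetric manifold homotopy equivalent to $M$ would be aspherical with hyperbolic fundamental group, so of rank one. Having odd dimension, it would be real hyperbolic. This is impossible, because $\pi_1(N)\subset\pi_1(M)$ is infinite and has property (T).

Let $\chi(r)$ be a cutoff function supported in $\{r<1\}$ and equal to $1$ on $\{r\le1/2\}$. For small $s_0>0$, add to the metric the tensor whose value at $y\in\nu$ is
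\[
-\sinh(2s_0)\,\lambda^2\chi(r)\,g_N(y\,\cdot\,,\,\cdot\,).
\]
The new metric $g$ still has negative curvature. Its lift to the bundle over $\mathbf H$ is invariant under each $\sigma_\ell$, so the sets \eqref{eq:fixed} are totally geodesic. For $|s|\le1/2$, their induced metric is
\[
ds^2+\lambda^2\big(\cosh^2s-s\sinh(2s_0)\big)g_\ell.
\]
The warping function has a critical point at $s_0$, so $\ell\times\{s_0\}$ is totally geodesic. These submanifolds foliate the hypersurface $S=\{r=s_0\}$. The compact leaves are dense, and by Moore's ergodicity theorem almost every leaf is dense in $S$.

Next we make the metric analytic. By the approximation theorem of Grauert \cite{Grauert}, $M$ has an analytic structure in which $\{r<1\}$ is analytically embedded. Then $S$ is analytic and $g$ is analytic near $S$. By Cartan's Theorems A and B \cite{Cartan}, the ideal sheaf $\mathcal I$ of $S$ is generated by finitely many global functions $\rho_i$, and there is a global analytic symmetric tensor $g_0$ congruent to $g$ modulo $\mathcal I^2$ along $S$. Write $g-g_0=\sum\rho_i\rho_jh_{ij}$ with $h_{ij}$ smooth, and replace each $h_{ij}$ by a close analytic approximation. This gives a negatively curved analytic metric with the same $1$-jet as $g$ along $S$, so the leaves remain totally geodesic.

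The hypersurface $S$ is not aspherical, so it is not totally geodesic. The dense leaves thus give the last assertion of the theorem. By analyticity, no open subset of $S$ is totally geodesic, so each proper closed geodesic submanifold meets $S$ in a nowhere dense set.

It remains to check maximality. The third alternative in Corollary~\ref{cor:finite} cannot hold for a subspace of dimension greater than $k$. This is clear for $k=8$, and for $k=4$ it follows from $\dim M=13<15$. As $M$ is not locally symmetric, every proper closed geodesic submanifold of dimension greater than $k$ lies in one of the finitely many $N_i\ne M$. Infinitely many compact leaves lie in none of these, and they are maximal.
\end{proof}

\subsection{Final questions}\label{ssec:questions}

We have not classified the families without rotations. For this reason we do not know whether Theorem~\ref{thm:main} holds in general for submanifolds of dimension $3$, $5$, $6$ or $7$. By Corollary~\ref{cor:finite}, all but finitely many of the submanifolds in a counterexample would lie in nonperiodic geodesic subspaces of dimension $4$ or $8$. For a family without rotations in these two dimensions, Proposition~\ref{prop:sphere} provides a subgroup $\Gam'$ whose limit set is a sphere.

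\begin{qtn}
Is $\Gam'$ always isomorphic to a quaternionic or octonionic hyperbolic lattice, with the members of the family corresponding to lines?
\end{qtn}

Our proofs use analyticity in an essential way, both to produce families and to control their singularities.

\begin{qtn}
Do Theorems~\ref{thm:main} and~\ref{thm:closure} hold for smooth metrics?
\end{qtn}

\begin{thebibliography}{99}

\bibitem{Anderson} M.~T. Anderson, Metrics of negative curvature on vector bundles, \emph{Proc. Amer. Math. Soc.} 99 (1987), 357--363.

\bibitem{BFMS1} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, Arithmeticity, superrigidity, and totally geodesic submanifolds, \emph{Ann. of Math.} 193 (2021), 837--861.

\bibitem{BFMS2} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds, \emph{Invent. Math.} 233 (2023), 169--222.

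\bibitem{BU} G.~Baldi and E.~Ullmo, Special subvarieties of non-arithmetic ball quotients and Hodge theory, \emph{Ann. of Math.} 197 (2023), 159--220.

\bibitem{Belegradek} I.~Belegradek, An assortment of negatively curved ends, \emph{J. Topol. Anal.} 5 (2013), arXiv:1212.3828.

\bibitem{Besse} A.~L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{BM} E.~Bierstone and P.~D. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem{BO} R.~L. Bishop and B.~O'Neill, Manifolds of negative curvature, \emph{Trans. Amer. Math. Soc.} 145 (1969), 1--49.

\bibitem{BottMilnor} R.~Bott and J.~Milnor, On the parallelizability of the spheres, \emph{Bull. Amer. Math. Soc.} 64 (1958), 87--89.

\bibitem{BG} M.~Brin and M.~Gromov, On the ergodicity of frame flows, \emph{Invent. Math.} 60 (1980), 1--7.

\bibitem{BL} S.~Buyalo and N.~Lebedeva, Dimensions of locally and asymptotically self-similar spaces, \emph{St. Petersburg Math. J.} 19 (2008), 45--65.

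\bibitem{Cartan} H.~Cartan, Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes, \emph{Bull. Soc. Math. France} 85 (1957), 77--99.

\bibitem{Corlette} K.~Corlette, Archimedean superrigidity and hyperbolic geometry, \emph{Ann. of Math.} 135 (1992), 165--182.

\bibitem{vdDM} L.~van den Dries and C.~Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.

\bibitem{Eberlein} P.~Eberlein, Isometry groups of simply connected manifolds of nonpositive curvature II, \emph{Acta Math.} 149 (1982), 41--69.

\bibitem{FJ} F.~T. Farrell and L.~E. Jones, Topological rigidity for compact non-positively curved manifolds, \emph{Proc. Sympos. Pure Math.} 54, Part 3 (1993), 229--274.

\bibitem{FFL} S.~Filip, D.~Fisher and B.~Lowe, Finiteness of totally geodesic hypersurfaces, arXiv:2408.03430.

\bibitem{Grauert} H.~Grauert, On Levi's problem and the imbedding of real-analytic manifolds, \emph{Ann. of Math.} 68 (1958), 460--472.

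\bibitem{GS} M.~Gromov and R.~Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992), 165--246.

\bibitem{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem{Kervaire} M.~Kervaire, Non-parallelizability of the $n$-sphere for $n>7$, \emph{Proc. Nat. Acad. Sci. U.S.A.} 44 (1958), 280--283.

\bibitem{Mane} R.~Ma\~n\'e, Invariant sets of Anosov's diffeomorphisms, \emph{Invent. Math.} 46 (1978), 147--152.

\bibitem{MM} G.~Margulis and A.~Mohammadi, Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces, \emph{Ergodic Theory Dynam. Systems} 42 (2022), 1188--1219.

\bibitem{NP} T.~T. Nguyen Phan, Nonpositively curved manifolds containing a prescribed nonpositively curved hypersurface, arXiv:1206.0098.

\bibitem{Ontaneda} P.~Ontaneda, Riemannian hyperbolization, \emph{Publ. Math. IH\'ES} 131 (2020), 1--72.

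\bibitem{Ostrand} P.~A. Ostrand, Dimension of metric spaces and Hilbert's problem 13, \emph{Bull. Amer. Math. Soc.} 71 (1965), 619--622.

\bibitem{Ratner} M.~Ratner, Raghunathan's topological conjecture and distributions of unipotent flows, \emph{Duke Math. J.} 63 (1991), 235--280.

\bibitem{Shah} N.~A. Shah, Closures of totally geodesic immersions in manifolds of constant negative curvature, in \emph{Group theory from a geometrical viewpoint}, World Scientific, 1991, 718--732.

\bibitem{Zeghib} A.~Zeghib, Subsystems of Anosov systems, \emph{Amer. J. Math.} 117 (1995), 1431--1448.

\bibitem{Zimmer} R.~J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
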